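\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\PV}{\mathbf P}
\newcommand{\EV}{\mathbf E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lmm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem*{condF}{Condition F}
\newtheorem*{condE}{Condition E}
\newtheorem*{condC}{Condition C}
\newtheorem*{condCO}{Condition C$_0$}

\title{On many-dimensional excited random walks\\ with cookies of arbitrary signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
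We consider excited random walks on $\Z^d$, $d\ge2$, with a bounded number of
i.i.d.\ cookies per site, whose drifts may point in any direction. We prove that
such a walk cannot trap itself: by time $n$ no site is visited more than $C\log n$
times if $d\ge3$, or $C\log^2n$ times if $d=2$. These are the orders for simple
random walk, and nothing is assumed about the sign, strength or ellipticity of the
cookies. We then prove a ballistic law of large numbers and a central limit theorem
under conditions which allow negative cookies and, for $d\ge3$, zero total drift.
For $d\ge3$ these walks obey the Erd\H os--Taylor law with the same constant as
simple random walk. In the plane, every sufficiently weak excitation with nonzero
mean total drift is ballistic. Finally, we obtain an Einstein relation for the
velocity, which in the plane has a logarithmic correction.
\end{abstract}

\section{Introduction and results}

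The excited random walk of Benjamini and Wilson \cite{BW03} is a nearest-neighbor
walk $(X_n,n\ge0)$ on $\Z^d$ with a parameter $p\in(1/2,1]$. On its first departure
from a site it eats a \emph{cookie}, and jumps by $e_1$ with probability $p/d$, by
$-e_1$ with probability $(1-p)/d$, and by each other unit vector with probability
$1/(2d)$. Later departures from that site are uniform. For $d\ge2$ this walk has
positive speed \cite{BW03,K03,K05} and satisfies a central limit theorem
\cite{BR07}. Zerner \cite{Z06} proved directional transience for i.i.d.\ stacks of
cookies with nonnegative drifts. Menshikov, Popov, Ram\'\i rez and Vachkovskaia
\cite{MPRV} proved ballisticity for a large class of processes which have a drift in
a direction $\ell$ at new sites and no drift elsewhere. Their central estimate is
that such a process visits at least $n^{1/2+\alpha}$ sites in $n$ steps.

In all these works $X_n\cdot\ell$ is a submartingale. What happens when different
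cookies push in different directions? In dimension one the answer is well understood
\cite{KZ08}. For $d\ge2$ the survey \cite{KZ13} reports little progress, and results
such as those of \cite{H12} need a high dimension. The first obstacle is that the
walk might trap itself, being pushed back by the partly eaten stacks along the
boundary of its range. One cookie per site is enough for this if the cookies point
towards the origin: the walk then fills a ball with only about $n^{d/(d+1)}$ sites
\cite{BNPS}. The same collapse is conjectured for the strongly once-reinforced walk,
whose rule is translation invariant (see \cite{BP26}). In this paper we show that no
such collapse occurs with finitely many i.i.d.\ cookies, and we use this to study
the velocity.

An \emph{environment} $\omega$ assigns to each $x\in\Z^d$ and $k\ge1$ a probability
vector $\omega(x,k,\cdot)$ on the unit vectors $\pm e_1,\dots,\pm e_d$. Under the
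quenched law $P_\omega$ the walk starts at $0$, and its $k$th departure from $x$ has
law $\omega(x,k,\cdot)$. Throughout, $d\ge2$ and the stacks
$\omega(x)=\omega(x,\cdot,\cdot)$ are i.i.d.\ under a law $\PV$. They may be
deterministic. We write $\IP=\int P_\omega\,d\PV$ for the annealed law, and
\[
L_n(x)=|\{0\le j<n:X_j=x\}|,\qquad L_n^*=\max_xL_n(x),\qquad
\RR_n=\{X_0,\dots,X_{n-1}\}.
\]
Let $\gamma_d$ be the probability that simple random walk never returns to its
starting point, so that $\gamma_2=0$. Put $g_n=1$ if $d\ge3$ and $g_n=\log n$ if
$d=2$.

\begin{condF}
There is an integer $M\ge1$ such that $\PV$-a.s.\ $\omega(0,k,e)=1/(2d)$ for all
$k>M$ and all $e$.
\end{condF}

This is the only assumption of our first result.

\begin{theo}\label{tlocal}
Assume Condition F. There exist $c,C>0$, depending only on $d$ and $M$, such that
for all $n\ge2$ and $t>0$,
\begin{equation}\label{elocal}
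\IP[L_n^*\ge t]\le Cn^de^{-ct/g_n}.
\end{equation}
In particular, for some $C'=C'(d,M)$, almost surely for all large $n$,
\begin{equation}\label{erange}
L_n^*\le C'g_n\log n\qquad\text{and}\qquad|\RR_n|\ge\frac{n}{C'g_n\log n}.
\end{equation}
\end{theo}

By a theorem of Erd\H os and Taylor \cite{ET60}, simple random walk attains the
order $g_n\log n$, so the bound on $L_n^*$ is sharp. The bound on the range has
exponent $1$ in place of $1/2+\alpha$. In the plane it gives
$\max_{j\le n}\|X_j\|\ge c\sqrt n/\log n$, so that no such walk is subdiffusive by
more than a logarithm. The proof also covers the once-reinforced walk on
\emph{directed} edges, for every value of the reinforcement (Section~\ref{slocal}).

We turn to the velocity. Let
\[
b_k(x)=\sum_e e\,\omega(x,k,e),\qquad D_k(x)=b_1(x)+\dots+b_k(x).
\]
We omit $x$ when $x=0$, and we put $D_\infty=D_M$. The mean total drift is
$\delta=\EV D_\infty$. For $\rho\in[0,1]$ let $N_\rho\in\{1,2,\dots,\infty\}$ be
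independent of $\omega$, with $N_\rho>k$ having probability $\rho^k$. For
$\ell\in\Sph^{d-1}$ define
\[
\mu(\rho,\ell)=\EV\Bigl[\min_{k\ge N_\rho}D_k\cdot\ell\Bigr].
\]
This is a polynomial in $\rho$, and $\mu(1,\ell)=\delta\cdot\ell$.

\begin{condE}
$\PV$-a.s., $\omega(0,k,e)>0$ for all $k$ and $e$.
\end{condE}

\begin{condC}
There exist an integer $K\ge1$ and $\rho\in[0,1)$ such that $\mu(\rho,\ell)>0$ and,
almost surely for every $n$,
\begin{equation}\label{ereturn}
P_\omega[X_{n+j}=X_n\text{ for some }1\le j\le K\mid X_0,\dots,X_n]\ge\rho.
\end{equation}
\end{condC}

\begin{condCO}
There exist $k_0\ge1$ and $\lambda>0$ such that, $\PV$-a.s., $D_k\cdot\ell\ge0$ for
all $k$ and $D_{k_0}\cdot\ell\ge\lambda$.
\end{condCO}

Inequality \eqref{ereturn} always holds with $\rho=0$. Hence a deterministic stack
satisfies Condition C for some $\ell$ whenever the convex hull of $D_1,\dots,D_M$
misses the origin. Condition C$_0$ holds, for example, for two cookies with drifts
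$b\ne0$ and $-b$. In dimension one that walk is recurrent \cite{KZ08}.

\begin{theo}\label{tball}
Let $\ell\in\Sph^{d-1}$ and assume Conditions F and E. Suppose that Condition C
holds, or that $d\ge3$ and Condition C$_0$ holds. Then:
\begin{itemize}
\item[(i)] There exists $v$ with $v\cdot\ell>0$ such that $X_n/n\to v$, $\IP$-a.s.
\item[(ii)] Under $\IP$, the process $n^{-1/2}(X_{\lfloor nt\rfloor}-ntv)$, $t\ge0$,
converges in law to a Brownian motion with nondegenerate covariance matrix.
\item[(iii)] If $d\ge3$, then $\IP$-a.s.
\[
\lim_{n\to\infty}\frac{L_n^*}{\log n}=\frac1{|\log(1-\gamma_d)|}.
\]
\end{itemize}
\end{theo}

The limit in (iii) is the one found in \cite{ET60} for simple random walk. It does
not depend on the cookies, however fast the walk moves.

Our last result concerns weak excitation. Given $\omega$ and $\eps\in(0,1)$, define
\[
\omega^\eps(x,k,e)=\frac{1-\eps}{2d}+\eps\,\omega(x,k,e).
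\]
In the next theorem $b_k$, $\delta$ and $\mu$ refer to $\omega$.

\begin{theo}\label{teinstein}
Assume Condition F.
\begin{itemize}
\item[(i)] Let $d=2$ and $\delta\ne0$. For all small $\eps$, the walk in
$\omega^\eps$ satisfies the conclusions of Theorem~\ref{tball} with
$\ell=\delta/\|\delta\|$, and its velocity is
\[
v(\eps)=\frac{\pi\eps}{2\log(1/\eps)}\Bigl(\delta+O\bigl(\log^{-1/2}(1/\eps)\bigr)\Bigr).
\]
\item[(ii)] Let $d\ge3$ and $\mu(1-\gamma_d,\ell)>0$ for some $\ell$. For all small
$\eps$, the walk in $\omega^\eps$ satisfies the conclusions of Theorem~\ref{tball},
and
\[
v(\eps)=\eps\sum_{k=1}^M\gamma_d(1-\gamma_d)^{k-1}\EV b_k+O(\eps^{2-2/d}).
\]
\end{itemize}
\end{theo}

Thus in the plane the total drift alone decides where a weakly excited walk goes,
whatever the signs and the order of the cookies. For the Benjamini--Wilson walk we
obtain, as $p\downarrow1/2$,
\begin{equation}\label{eBW}
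v\cdot e_1\sim\frac{\pi(2p-1)}{4|\log(2p-1)|}\quad(d=2),\qquad\qquad
v\cdot e_1\sim\frac{\gamma_d}{d}(2p-1)\quad(d\ge3).
\end{equation}
Pham \cite{P15,P16} studied the derivative of this speed at $p=1/2$ for $d\ne3$, and
we claim no novelty for \eqref{eBW} when $d\ge4$. For Einstein relations for Markov
processes in random media, see \cite{GMP12,G16}.

Some natural questions are not settled here. Theorem~\ref{tlocal} falls short of
transience in $d\ge3$ by a logarithm. Conditions C and C$_0$ are only sufficient
conditions for ballisticity. In particular, we do not prove
Theorem~\ref{teinstein}(ii) under the sole assumption that its leading term is
nonzero.

To prove Theorem~\ref{tlocal} we force all the cookies in a large cube to be eaten,
whether or not the walk comes for them. This creates particles and holes, and the
particles then move as simple random walks. Their total activity dominates the local
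time of the walk, and it solves an obstacle problem with a martingale error. The
ingredients are the stacks of Diaconis and Fulton \cite{DF91}, the least action
principle (see \cite{FL13}), and a particle--hole system like that of \cite{CRS14}.
The renewal arguments follow \cite{SZ99,BR07,MPRV}. For Theorem~\ref{teinstein} we
evaluate the potential of the visited set at the position of the walk, an idea used
by Qin \cite{Q26} for balanced excited walks.

The plan is as follows. Section~\ref{sren} introduces the regeneration times and
states the bound on their moments. Section~\ref{smain} derives the three theorems
from estimates whose proofs are postponed. Section~\ref{sdispl} contains the
estimates on the displacement, which rely on Theorem~\ref{tlocal}.
Section~\ref{slocal}, which is independent of the other sections, contains the
estimates on local times.

\section{The renewal structure}\label{sren}

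It is convenient to sample the jumps in advance. Given $\omega$, let the
$\xi(x,k)$ be independent with laws $\omega(x,k,\cdot)$, and let $\xi(x,k)$ be the
$k$th jump of the walk from $x$. We call these variables \emph{arrows}. Under $\IP$
the sequences $\xi(x,\cdot)$, $x\in\Z^d$, are i.i.d.

To treat Theorems~\ref{tball} and~\ref{teinstein} together we carry a parameter
$\eps\in(0,1]$. In this section and in Section~\ref{sdispl} we assume Conditions F
and E, and one of the following:
\begin{itemize}
\item[(a)] Condition C holds, $\|b_k\|\le\eps$ a.s.\ for all $k$, and
$\mu(\rho,\ell)\ge\lambda\eps$, where $\lambda>0$;
\item[(b)] $d\ge3$, Condition C$_0$ holds, and $\eps=1$.
\end{itemize}
The constants $c,C$ may change from line to line. In case (a) they depend only on
$d,M,K,\lambda$, and not on $\eps$. In case (b) they may depend on $\PV$.

Call $n\ge1$ a \emph{regeneration time} if
\[
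X_j\cdot\ell<X_n\cdot\ell\le X_k\cdot\ell\qquad\text{for all }j<n\le k,
\]
and let $\tau_1<\tau_2<\cdots$ be these times, with $\tau_0=0$. Put
\[
T=\inf\{n:X_n\cdot\ell<0\},\qquad\psi=\IP[T=\infty].
\]
The next proposition is proved in Section~\ref{smoments}.

\begin{prop}\label{preg}
We have $X_n\cdot\ell\to\infty$ a.s., $\psi>0$, and for every $a\ge1$
\[
\|\tau_1\|_{L^a}\le C_a(\eps^4\psi)^{-2}.
\]
In case (a), if $\omega(0,1,e)\ge1/(4d)$ a.s.\ for all $e$ and $\eps$ is small
enough, then $\psi\ge c\eps^4$.
\end{prop}

We use the standard renewal property for i.i.d.\ environments; see \cite{SZ99},
\cite[Section 3.2]{MPRV} and \cite[Section 4]{KZ13}. If $X_n\cdot\ell\to\infty$
a.s.\ and $\psi>0$, then all $\tau_k$ are finite and the pieces
\[
(X_{\tau_k+j}-X_{\tau_k},\ 0\le j\le\tau_{k+1}-\tau_k),\qquad k\ge0,
\]
are independent. For $k\ge1$ they have the law of $(X_j,0\le j\le\tau_1)$ under
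$\IP[\,\cdot\mid T=\infty]$. We define
\[
v=\frac{\IE[X_{\tau_1}\mid T=\infty]}{\IE[\tau_1\mid T=\infty]}.
\]

\begin{lmm}\label{lfinite}
For all $n\ge1$, $\ \|\IE X_n-nv\|\le4(n\,\IE\tau_1^2/\psi)^{1/2}$.
\end{lmm}

\begin{proof}
The sequence $X_{\tau_k}-\tau_kv$, $k\ge1$, is a martingale, and
$\nu=\min\{k\ge1:\tau_k\ge n\}$ is a stopping time with $\nu\le n$. Since
$\|v\|\le1$, optional stopping gives
$\|\IE X_n-nv\|\le2\IE\tau_1+2\IE(\tau_\nu-n)$. Moreover
$(\tau_\nu-n)^2\le\sum_{k\le n}(\tau_k-\tau_{k-1})^2$, and each term of this sum has
mean at most $\IE\tau_1^2/\psi$.
\end{proof}

\section{Proofs of the theorems}\label{smain}

\subsection{Proofs of Theorems~\ref{tlocal} and~\ref{tball}}

Inequality \eqref{elocal} is the case $M(x)\equiv M$ of Proposition~\ref{plocal}.
Then \eqref{erange} follows from the Borel--Cantelli lemma and the inequality
$n\le|\RR_n|L_n^*$.

Under the assumptions of Theorem~\ref{tball}, (a) or (b) holds with $\eps=1$. By
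Proposition~\ref{preg}, $\tau_1$ has all moments. The law of large numbers and the
invariance principle then follow from the renewal property, as in \cite{S00} and
\cite[Section 3.2]{MPRV}. The velocity is $v$, and $v\cdot\ell>0$. The covariance
matrix is a positive multiple of that of $X_{\tau_1}-\tau_1v$ given $T=\infty$.

Let $w$ lie in the kernel of this matrix. Then a.s.\ on $\{T=\infty\}$ we have
$w\cdot(X_n-nv)=0$ at every regeneration time $n$. Let $e$ be a unit lattice vector
maximizing $e\cdot\ell$, and let $e'$ be any unit lattice vector. Each of the
sequences of jumps $(e)$ and $(e,e',e,e)$ has positive probability of being made
first and ending at a regeneration time, with $T=\infty$. Hence $w\cdot(e'-v)=0$ for
all $e'$, and $w=0$. This proves (i) and (ii).

For (iii) we need the following refinement of \eqref{elocal}, proved in
Section~\ref{ssharp}.

\begin{prop}\label{psharp}
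Let $d\ge3$ and assume Condition F. For every $\sigma>1-\gamma_d$ there is $C$ such
that $\IP[L_n^*\ge k]\le Cn^C\sigma^k$ for all $n\ge2$ and $k\ge1$.
\end{prop}

Let $1-\gamma_d<\sigma<\sigma'<1$. For $\alpha>0$ small enough,
\[
\IP[L^*_{\tau_1}\ge k]\le\IP[\tau_1>e^{\alpha k}]+Ce^{C\alpha k}\sigma^k\le C(\sigma')^k,
\]
because $\tau_1$ has all moments. The same bound, divided by $\psi$, holds for each
later piece of the walk. The time intervals $[\tau_i,\tau_{i+1})$ are spent in
disjoint sets, and the first $n$ of them cover $[0,n)$. By Borel--Cantelli,
$\limsup L_n^*/\log n\le1/|\log\sigma'|$ a.s.

Now let $0<\sigma<1-\gamma_d$. Choose $R$ such that simple random walk returns
within $R$ steps with probability at least $\sigma$. Given the past of the walk, its
annealed jump probabilities take finitely many values, all positive. So from any
history, with probability at least $c(R)>0$, the walk follows a fixed closed path
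that eats all cookies within distance $R$ of its position. It then returns there $k$
times within $kR$ steps with probability at least $\sigma^k$. Take
$k=\lfloor(1-\theta)\log n/|\log\sigma|\rfloor$ with $\theta\in(0,1)$. Before time
$n$ there is room for $cn/\log n$ such trials, each with conditional probability of
success at least $cn^{\theta-1}$. By Borel--Cantelli,
$\liminf L_n^*/\log n\ge(1-\theta)/|\log\sigma|$ a.s. This proves (iii). \qed

\subsection{Proof of Theorem~\ref{teinstein}}

In both parts we have $\mu(1-\gamma_d,\ell)>0$. Choose $\rho<\rho'<1-\gamma_d$ with
$\lambda:=\mu(\rho,\ell)>0$. Choose $K$ such that simple random walk returns within
$K$ steps with probability at least $\rho'$. If $(1-\eps)^K\rho'\ge\rho$, then
$\omega^\eps$ satisfies \eqref{ereturn}. Its drifts are $\eps b_k$, so we are in
case (a), with $K$ and $\lambda$ independent of $\eps$. In particular
Theorem~\ref{tball} applies.

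From now on $X$ is the walk in $\omega^\eps$, with $\eps$ small, and
$n=\lceil\eps^{-100}\rceil$. Let
\[
q_k=\frac1n\,\IE|\{x:L_n(x)\ge k\}|.
\]
Proposition~\ref{preg} gives $\IE\tau_1^2/\psi\le C\eps^{-36}$, so
$\|\IE X_n/n-v(\eps)\|\le C\eps^{32}$ by Lemma~\ref{lfinite}. Given the path up to
its $k$th visit to $x$, where $k\le M$, the stack $\omega(x)$ has density
$1+O(\eps)$ with respect to its original law. The conditional mean of the next jump
is therefore $\eps\EV b_k+O(\eps^2)$. It follows that
\begin{equation}\label{evq}
v(\eps)=\eps\sum_{k=1}^Mq_k\,\EV b_k+O(\eps^2q_1+\eps^{32}).
\end{equation}

To find the $q_k$ we need to know that the range is thin around most of its points.
Let $B(x,r)$ be the closed Euclidean ball. The following is proved in
Section~\ref{sthin}.

\begin{prop}\label{pthin}
In case (a), for every $n$ there are random radii $r(x)\ge1/\eps$, $x\in\RR_n$, such
that
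\begin{align}
|\RR_n\cap B(x,r)|&\le Cr/\eps&&\text{for all }r\ge r(x),\label{ethin1}\\
\IE|\{x\in\RR_n:\eps r(x)>t\}|&\le Cn/t&&\text{for all }t>0.\label{ethin2}
\end{align}
\end{prop}

Put $s=\eps^{-1}\log^3(1/\eps)$ if $d=2$, and $s=\eps^{-2}$ if $d\ge3$. Write
$\nabla_ef(x)=f(x+e)-f(x)$ and $\Delta f=\frac1{2d}\sum_e\nabla_ef$. For $d\ge3$ let
$f_0$ be the Green function of simple random walk. For $d=2$ let $f_0$ be
$\frac2\pi\log s$ minus the potential kernel. Then $\Delta f_0=-\one_{\{0\}}$. By
\cite[Theorems 4.3.1 and 4.4.4]{LL10}, $|\nabla_ef_0(x)|\le C(1+\|x\|)^{1-d}$, and
$|f_0(x)|\le Cs^{2-d}$ for $s/5\le\|x\|\le s$.

Let $f(x)=f_0(x)\chi(x/s)$, where $\chi$ is a fixed smooth function equal to $1$ on
$B(0,1/4)$ and to $0$ outside $B(0,1/2)$. Then
\begin{equation}\label{ef}
|\Delta f+\one_{\{0\}}|\le Cs^{-d}\one_{B(0,s)},\qquad
|\nabla_ef(x)|\le\frac{C\one_{B(0,s)}(x)}{(1+\|x\|)^{d-1}},\qquad
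\sum_x|f(x)|\le Cs^2.
\end{equation}
Also $f(0)=\frac2\pi\log s$ if $d=2$, and $f(0)=1/\gamma_d$ if $d\ge3$.

Fix $k\le M$. Let $\A_j$ be the set of sites visited at least $k$ times during
$[0,j]$, and put $U_j=\sum_{y\in\A_j}f(X_j-y)$. The only site that can join this set
at time $j+1$ is $X_{j+1}$. Hence
\begin{equation}\label{eU}
U_{j+1}-U_j=\sum_{y\in\A_j}\bigl(f(X_{j+1}-y)-f(X_j-y)\bigr)
+f(0)\bigl(|\A_{j+1}|-|\A_j|\bigr).
\end{equation}
For a uniform jump, the sum in \eqref{eU} has conditional mean
$\sum_{y\in\A_j}\Delta f(X_j-y)$. The actual law of the jump is within $\eps$ of
uniform in total variation, and it is uniform except at the first $M$ visits to each
site. Further, the expected number of $j<n$ with $X_j\in\A_j$ is
$n(1-q_1-\dots-q_{k-1})$. Summing \eqref{eU} over $j<n$ and using \eqref{ef}, we get
\begin{equation}\label{ebalance}
\bigl|f(0)q_k-(1-q_1-\dots-q_{k-1})\bigr|\le C(s^2/n+I_1+I_2),
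\end{equation}
where
\[
I_1=\frac1n\IE\sum_{j<n}\frac{|\RR_n\cap B(X_j,s)|}{s^d},\qquad
I_2=\frac\eps n\IE\sum_{x\in\RR_n}\ \sum_{y\in\RR_n\cap B(x,s)}(1+\|x-y\|)^{1-d}.
\]

Each term in $I_1$ is at most $C$. If $r(X_j)\le s$, it is at most $C/(\eps s)$ by
\eqref{ethin1}. By \eqref{ethin2} the expected number of sites with $r(x)>s$ is at
most $Cn/(\eps s)$. By Theorem~\ref{tlocal}, with probability at least $1-1/n$, each
site is visited at most $C\log^2n$ times. Thus
\begin{equation}\label{eI1}
I_1\le\frac{C\log^2(1/\eps)}{\eps s}.
\end{equation}

For $I_2$, note that the sum of $(1+\|x-y\|)^{1-d}$ over any $m$ sites $y$ is at
most $Cm^{1/d}$. So by \eqref{ethin1} the sites in $B(x,r(x))$ contribute at most
$C(r(x)/\eps)^{1/d}$ to the inner sum. For $r\ge r(x)$, those with
$r<\|x-y\|\le2r$ contribute at most $Cr^{2-d}/\eps$. By \eqref{ethin2},
\[
\frac1n\IE\sum_{x\in\RR_n}(\eps r(x))^{1/d}\le\int_0^\infty\min(q_1,Ct^{-d})\,dt
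\le Cq_1^{1-1/d}.
\]
Summing over the radii $r=2^mr(x)\le s$, we obtain
\begin{equation}\label{eI2}
I_2\le Cq_1^{1/2}+Cq_1\log(\eps s)\quad(d=2),\qquad\qquad
I_2\le C\eps^{1-2/d}\quad(d\ge3).
\end{equation}

If $d\ge3$, then \eqref{ebalance}--\eqref{eI2} and induction on $k$ give
$q_k=\gamma_d(1-\gamma_d)^{k-1}+O(\eps^{1-2/d})$. If $d=2$, then
$\log(\eps s)=3\log\log(1/\eps)$, and the case $k=1$ of \eqref{ebalance} gives
$q_1\le C/\log(1/\eps)$. Inserting this into \eqref{eI2}, and using $q_k\le q_1$, we
find $f(0)q_k=1+O(\log^{-1/2}(1/\eps))$ for all $k\le M$. In both cases the theorem
follows from \eqref{evq}. \qed

\section{Displacement estimates and moments of the regeneration times}\label{sdispl}

\subsection{The drift collected at each site}\label{sthin}

The next lemma takes the place of the submartingale property. All cookies at a site
receive the same weight, so only their partial sums matter.

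\begin{lmm}\label{ldrift}
In case (a), let $w:\Z^d\to[0,1]$ be deterministic. There is a martingale $W$ with
$W_0=0$ and increments bounded by $C$ such that, for all $n$,
\[
\sum_{j<n}w(X_j)(X_{j+1}-X_j)\cdot\ell\ge\lambda\eps\sum_{x\in\RR_n}w(x)+W_n-C\eps,
\qquad\IE W_n^2\le C\,\IE\sum_{j<n}w(X_j).
\]
\end{lmm}

\begin{proof}
Let $\F_n$ be generated by $X_0,\dots,X_n$ and $\omega(X_0),\dots,\omega(X_{n-1})$.
The process
\[
W'_n=\sum_{j<n}w(X_j)(X_{j+1}-X_j)\cdot\ell-\sum_{x\in\RR_n}w(x)D_{L_n(x)}(x)\cdot\ell
\]
is a martingale for this filtration, and $|W'_{n+1}-W'_n|\le2w(X_n)$. Put $J=KM$ and
\[
Z_j=\one_{\{X_j\notin\RR_j\}}\,w(X_j)\min_{k\ge L_{j+J}(X_j)}D_k(X_j)\cdot\ell.
\]
This variable is $\F_{j+J}$-measurable, and $|Z_j|\le M\eps$.

On $\{X_j\notin\RR_j\}$ the stack $\omega(X_j)$ has its original law given $\F_j$.
By \eqref{ereturn}, given $\F_j$ and all of $\omega$, the variable
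$L_{j+J}(X_j)\wedge M$ stochastically dominates $N_\rho\wedge M$. The function
$i\mapsto\min_{k\ge i}D_k\cdot\ell$ is nondecreasing, and constant for $i\ge M$.
Therefore
\begin{equation}\label{eZ}
\IE[Z_j\mid\F_j]\ge\lambda\eps\,w(X_j)\one_{\{X_j\notin\RR_j\}}.
\end{equation}
The process $W''_n=\sum_{j<n}(\IE[Z_j\mid\F_n]-\IE[Z_j\mid\F_j])$ is a martingale,
with
\[
|W''_{n+1}-W''_n|\le2M\eps\sum_{n-J<j\le n}w(X_j).
\]
If $x$ is first visited at a time $j\le n-J$, then
$w(x)D_{L_n(x)}(x)\cdot\ell\ge Z_j=\IE[Z_j\mid\F_n]$. There are at most $J$ other
sites in $\RR_n$. With \eqref{eZ} this gives
\[
\sum_{x\in\RR_n}w(x)D_{L_n(x)}(x)\cdot\ell\ge W_n''+\lambda\eps\sum_{x\in\RR_n}w(x)-2MJ\eps.
\]
Take $W=W'+W''$. The bound on $\IE W_n^2$ follows from the bounds on the increments.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pthin}]
For $r\ge1$ and $i\in\Z$, let $m_i$ be the number of sites of $\RR_n$ in the slab
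$\{x:(i-1)r\le x\cdot\ell\le(i+2)r\}$. Let $t_i$ be the number of $j<n$ with
$(i-3)r\le X_j\cdot\ell\le(i+4)r$, so that $\sum_it_i\le8n$. Choose a function
$\varphi$ whose derivative equals $1$ on $[(i-1)r,(i+2)r]$, vanishes outside
$[(i-2)r,(i+3)r]$, and is linear in between. Taylor's formula gives
\[
\sum_{j<n}\varphi'(X_j\cdot\ell)(X_{j+1}-X_j)\cdot\ell\le4r+t_i/r.
\]
Apply Lemma~\ref{ldrift} with $w(x)=\varphi'(x\cdot\ell)$, and use
$|W_n|\le r+W_n^2/r$. For a constant $C_0$ we get
\[
\lambda\eps m_i\le C_0r+(t_i+W_n^2)/r,\qquad\IE W_n^2\le C\,\IE t_i.
\]
Call the slab \emph{overfull} if $\lambda\eps m_i>2C_0r$. In that case
$\lambda\eps m_i\le2(t_i+W_n^2)/r$. Hence the expected number of sites of $\RR_n$ in
overfull slabs of scale $r$ is at most $Cn/(\eps r)$.

Consider the scales $2^m/\eps$, $m\ge0$. Let $r(x)$ be the smallest of them such
that $x$ lies in no overfull slab of this scale or a larger one. Summing the last
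bound over the scales gives \eqref{ethin2} for $t\ge1$, and the case $t<1$ is
trivial. Every ball $B(x,r)$ is contained in a slab of scale $r$, which gives
\eqref{ethin1}.
\end{proof}

\subsection{Displacement estimates}

In case (b) an exhausted site may contribute no drift. We show instead that many
sites are visited exactly $k_0$ times. Let $\partial_n$ be the set of sites outside
$\RR_n\cup\{X_n\}$ which have a neighbor in $\RR_n$.

\begin{lmm}\label{lpattern}
Assume Conditions F and E, and fix $k_0\ge1$. There is $c_0>0$ such that for all
$n,m\ge1$, with $j=\lfloor c_0m\rfloor$,
\[
\IP\bigl[\,|\partial_n|\ge m,\ |\{x:L_n(x)=k_0\}|\le j\,\bigr]\le2^{-j}.
\]
\end{lmm}

\begin{proof}
The annealed probability of a path of length $n$ is $(2d)^{-n}$ times a product with
one factor for each site. This factor depends only on the first $M$ jumps from the
site, or on all of them if there are fewer. So it takes finitely many values, all
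positive.

Let $\Gamma$ be the set of paths in the event, and suppose $j\ge1$. Take a path in
$\Gamma$ and a set $S\subset\partial_n$ with $|S|=j$. For each $y\in S$, insert
$k_0$ round trips to $y$ at the first time the original path is at a neighbor of
$y$, using a fixed order in case of ties. The new path has length $n+2k_0j$, and at
most $2j$ factors have changed. Its probability is therefore at least $c_1^j$ times
that of the original path, for some $c_1\in(0,1)$.

In the new path the sites of $S$ have local time $k_0$, and the sites where
insertions were made have local time larger than $k_0$. So at most $2j$ sites have
local time $k_0$, and there are at most $4^j$ possibilities for $S$. The new path
and $S$ determine the original path. Hence
$\binom mjc_1^j\,\IP[\Gamma]\le4^j$. Since $\binom mj\ge(m/j)^j$, we may take
$c_0=c_1/8$.
\end{proof}

\begin{prop}\label{padvance}
In cases (a) and (b), for all $n\ge\eps^{-4}$,
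\[
\IP[X_n\cdot\ell\le\sqrt n\,]\le C\exp(-n^{1/20}).
\]
\end{prop}

\begin{proof}
We may assume that $n$ exceeds a large constant. By Theorem~\ref{tlocal} with
$t=n^{1/10}$, we have $|\RR_n|\ge n^{9/10}$ outside an event of probability at most
$C\exp(-n^{1/20})$.

In case (a), Lemma~\ref{ldrift} with $w\equiv1$ then gives
$X_n\cdot\ell\ge\lambda n^{13/20}+W_n-C$. Azuma's inequality finishes the proof.

In case (b) we have $d\ge3$, so the isoperimetric inequality gives
$|\partial_n|\ge cn^{3/5}$. By Lemma~\ref{lpattern} and Condition C$_0$,
\[
\sum_{x\in\RR_n}D_{L_n(x)}(x)\cdot\ell\ge cn^{3/5}
\]
outside a further event of probability at most $C\exp(-cn^{3/5})$. This sum differs
from $X_n\cdot\ell$ by a martingale with increments bounded by $2$, and Azuma's
inequality applies again.
\end{proof}

\subsection{Proof of Proposition~\ref{preg}}\label{smoments}

Let $\Theta=\sup\{n:X_n\cdot\ell\le\sqrt n\}$. By Proposition~\ref{padvance},
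\begin{equation}\label{eTheta}
\IP[\Theta>n]\le C\exp(-n^{1/30})\quad\text{for }n\ge\eps^{-4},
\qquad\|\Theta\|_{L^a}\le C_a\eps^{-4}.
\end{equation}
In particular $X_n\cdot\ell\to\infty$ a.s. Note that $T\le\Theta$ on $\{T<\infty\}$.

Choose a unit lattice vector $e$ with $e\cdot\ell>0$, and $m$ such that
$\inf_nX_n\cdot\ell\ge-me\cdot\ell$ with positive probability. Put an extra arrow
$e$ in front of the arrows at each of $-e,\dots,-me$. By Conditions F and E, the law
of the new arrows is absolutely continuous with respect to the original law. With
the new arrows, the walk from $-me$ goes straight to $0$ and then follows $X$. By
translation invariance, $\psi>0$.

Let $S_1$ be the first time when $X_n\cdot\ell>0$. If $S_i<\infty$, let $T_i$ be the
first later time when $X_n\cdot\ell<X_{S_i}\cdot\ell$. Let $S_{i+1}$ be the first
time after $T_i$ when $X_n\cdot\ell$ exceeds its previous maximum. Then $\tau_1=S_i$
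for the first $i$ with $T_i=\infty$, and
\[
X_{\tau_1}\cdot\ell\le1+\sum_{i\ge1}(T_i-S_i+1)\one_{\{T_i<\infty\}}.
\]
At time $S_i$ no arrow in $\{x:x\cdot\ell\ge X_{S_i}\cdot\ell\}$ has been used. So,
given the past, $T_i-S_i$ has the law of $T$. By Minkowski's inequality,
\[
\|X_{\tau_1}\cdot\ell\|_{L^a}\le1+\|\Theta+1\|_{L^a}\sum_{i\ge1}(1-\psi)^{(i-1)/a}
\le\frac{C_a}{\eps^4\psi}.
\]
By the definition of $\Theta$ we have $\tau_1\le\Theta+(X_{\tau_1}\cdot\ell)^2$, and
the moment bound follows.

For the last assertion let $n=\lceil\eps^{-4}\rceil$. Lemma~\ref{ldrift} with
$w\equiv1$, stopped at $T\wedge n$, gives
\[
-C\eps\le\IE[X_{T\wedge n}\cdot\ell]\le n\IP[T>n]+\IE[X_1\cdot\ell;\,T=1]
\le n\IP[T>n]-\frac1{4d^{3/2}}.
\]
So $\IP[T>n]\ge c/n$ for small $\eps$. By \eqref{eTheta},
$\psi\ge c/n-\IP[\Theta>n]\ge c'\eps^4$. \qed

\section{On the number of visits to a site}\label{slocal}

\subsection{Particles and holes}

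We work in a slightly more general setting. Suppose that the pairs
$(M(x),\xi(x,\cdot))$, $x\in\Z^d$, are i.i.d., where $M(x)$ is a nonnegative integer
and $\xi(x,\cdot)$ is a sequence of arrows. Suppose also that, given $M(x)$ and the
first $M(x)$ arrows, the remaining arrows at $x$ are independent and uniform. The
walk starts at $0$ and follows the arrows.

\begin{prop}\label{plocal}
If $\IE e^{\alpha M(0)}\le2$ for some $\alpha>0$, then \eqref{elocal} holds with
constants depending only on $d$ and $\alpha$.
\end{prop}

An example is the directed once-reinforced walk, which chooses an outgoing edge with
weight $a>0$ if it has already used that directed edge, and with weight $1$
otherwise. There $M(x)$ is the number of departures needed to use all the edges out
of $x$.

\begin{proof}
Let $\Lambda=[-n,n]^d\cap\Z^d$. Let $G(x,y)$ be the Green function of simple random
walk killed on leaving $\Lambda$. It is symmetric, it vanishes unless
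$x,y\in\Lambda$, and $\Delta G(\cdot,y)=-\one_{\{y\}}$ on $\Lambda$. Put
$g=\max_yG(y,y)$, so that $1\le g\le Cg_n$. We write
$\langle\eta,F\rangle=\sum_{x\in\Lambda}\eta(x)F(x)$ and
$a_F(x)=\max_e|\nabla_eF(x)|$.

\smallskip
\emph{Step 1: a dominating system.} Put one particle at $0$. At every $x\in\Lambda$
use the first $M(x)$ arrows, each moving one unit of mass from $x$ to the neighbor
it points to, even if $x$ holds no mass. The resulting signed configuration is
\[
\eta_0=\one_{\{0\}}+\sum_{x\in\Lambda}\ \sum_{k\le M(x)}
\bigl(\one_{\{x+\xi(x,k)\}}-\one_{\{x\}}\bigr).
\]
Then, as long as some site of $\Lambda$ has positive mass, take the first such site
in a fixed order and move one unit along its next unused arrow. Let $\eta_i$ be the
configuration after $i$ such moves, and $u_i(x)$ the number of these moves made from
$x$. Given the past, each move is uniform.

The procedure stops a.s. Indeed, let $H(x)$ be the mean exit time of simple random
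walk from $\Lambda$. Then $\langle\eta_i^+,H\rangle$ is nonnegative, and at each
move it decreases in conditional mean by at least one. We keep all processes
constant after the last move. Let $\eta$ and $u$ be the final values, and let
$u^*=\max_xu(x)$. A site from which a move has been made never has negative mass
afterwards. Hence
\begin{equation}\label{ecompl}
\eta\le0\text{ on }\Lambda,\qquad\text{and}\qquad u(x)=0\text{ whenever }\eta(x)<0.
\end{equation}

We claim that
\begin{equation}\label{eleast}
L_n(x)\le M(x)+u(x)\qquad\text{for all }x\in\Lambda.
\end{equation}
The walk stays in $\Lambda$ up to time $n$. If \eqref{eleast} fails, consider the
first time when the walk is about to use an arrow not used by the system, say at
$x$. It has then been at $x$ exactly $M(x)+u(x)+1$ times. Each of these visits,
except one at time $0$, began with a different arrow used by the system. The system
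has thus brought at least $M(x)+u(x)+1$ units to $x$, counting the initial particle,
and it has removed $M(x)+u(x)$. So $\eta(x)\ge1$, which contradicts \eqref{ecompl}.

\smallskip
\emph{Step 2: the maximum principle.} For $y\in\Lambda$ define
\[
\Phi_i(y)=u_i(y)+\langle\eta_i,G(\cdot,y)\rangle,\qquad
h(y)=-\langle\eta,G(\cdot,y)\rangle,
\]
and let $\Phi$ be the final value of $\Phi_i$. Then $u=\Phi+h$. The function $h$ is
nonnegative, vanishes outside $\Lambda$, and is harmonic at the sites of $\Lambda$
where $\eta=0$. So, unless $h\equiv0$, it attains its maximum at a site where
$\eta<0$. At such a site $h=-\Phi$ by \eqref{ecompl}. Consequently,
\begin{equation}\label{emax}
u^*\le2\max_{y\in\Lambda}|\Phi(y)|.
\end{equation}

\smallskip
\emph{Step 3: the martingale.} For a nonempty $S\subset\Lambda$, let $\Phi_i(S)$ and
$G_S$ be the averages of $\Phi_i(y)$ and $G(\cdot,y)$ over $y\in S$. Put
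$\mathcal E(S)=|S|^{-2}\sum_{y,y'\in S}G(y,y')$. Summation by parts gives
\begin{equation}\label{eenergy}
\sum_xa_{G_S}(x)^2\le\sum_{x,e}(\nabla_eG_S(x))^2=4d\,\mathcal E(S).
\end{equation}
A move from $x$ in direction $e$ changes $\Phi_i(S)$ by
$|S|^{-1}\one_S(x)+\nabla_eG_S(x)$. This increment has conditional mean zero and
lies in an interval of length $2a_{G_S}(x)$. By Hoeffding's lemma, for every real
$\beta$,
\[
\exp\Bigl(\beta(\Phi_i(S)-\Phi_0(S))-\frac{\beta^2}2\sum_xu_i(x)a_{G_S}(x)^2\Bigr)
\]
is a supermartingale. Fatou's lemma and \eqref{eenergy} give
\begin{equation}\label{eexp}
\IE\exp\bigl(\beta(\Phi(S)-\Phi_0(S))-2d\beta^2\mathcal E(S)u^*\bigr)\le1.
\end{equation}
Taking $S=\{y\}$ and $\beta=\pm1/(16dg)$, we obtain
\begin{equation}\label{emart}
\IP\bigl[|\Phi(y)-\Phi_0(y)|\ge u^*/8+t\bigr]\le2e^{-t/(16dg)}.
\end{equation}

\smallskip
\emph{Step 4: the initial configuration.} For any $F$ vanishing outside $\Lambda$,
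\begin{equation}\label{einit}
\langle\eta_0,F\rangle=F(0)+\sum_{x\in\Lambda}Y_x,\qquad
Y_x=\sum_{k\le M(x)}\nabla_{\xi(x,k)}F(x).
\end{equation}
The $Y_x$ are independent, and $|Y_x|\le M(x)a_F(x)$. Let $\kappa_e$ be the mean
number of arrows $e$ among the first $M(x)$ at $x$. This number does not depend on
$x$, so the sum of the means telescopes:
\begin{equation}\label{etele}
\sum_{x\in\Lambda}\IE Y_x=\sum_e\kappa_e\sum_{x\in\Lambda}\nabla_eF(x)
=-\sum_e\kappa_e\sum_{x\in\Lambda:\,x-e\notin\Lambda}F(x).
\end{equation}
This is the step that fails for the walk excited towards the origin.

Now take $F=G(\cdot,y)$. The last inner sum in \eqref{etele} is $2d$ times the
probability that simple random walk from $y$ leaves $\Lambda$ by a jump $-e$. Hence
$|\IE\Phi_0(y)|\le g+C$. Moreover $a_F\le2d$, since $F/(2d)$ is the voltage of a
unit current and no edge carries more than the total current. So there is
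$\beta_0>0$ such that
$\IE e^{\beta(Y_x-\IE Y_x)}\le\exp(C\beta^2a_F(x)^2)$ for $|\beta|\le\beta_0$. Using
\eqref{eenergy} and $\beta=\pm\beta_0/g$, we get
\begin{equation}\label{ePhi0}
\IP[|\Phi_0(y)|\ge t]\le Ce^{-ct/g}.
\end{equation}

If the events in \eqref{emart} and \eqref{ePhi0} fail for all $y\in\Lambda$, then
\eqref{emax} gives $u^*\le u^*/4+4t$. Therefore
\begin{equation}\label{eustar}
\IP[u^*\ge6t]\le Cn^de^{-ct/g}.
\end{equation}
Since also $\IP[\max_{x\in\Lambda}M(x)\ge t]\le Cn^de^{-\alpha t}$, the proposition
follows from \eqref{eleast}.
\end{proof}

\subsection{Proof of Proposition~\ref{psharp}}\label{ssharp}

We keep the notation of the last proof, with $M(x)\equiv M$. Now $g\le1/\gamma_d$.
We may assume that $k$ is large. Choose first $z$ large and then $\theta>0$ small,
so that
\[
\sigma_1:=1-\frac z{1+z/\gamma_d}\qquad\text{satisfies}\qquad
\sigma_1e^{2z\theta}\le\sigma.
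\]
Let $F_y=\log(1+zG(\cdot,y))$. Call an event \emph{negligible} if its probability is
at most $Cn^C\sigma_1^k$, with $C$ independent of $n$ and $k$.

By \eqref{eustar}, the event $\{u^*>C_1k\}$ is negligible if $C_1$ is large enough.
We have $0\le F_y\le zG(\cdot,y)$ and $a_{F_y}\le za_{G(\cdot,y)}$. So by
\eqref{eenergy}, \eqref{einit}, \eqref{etele} and Hoeffding's inequality,
\begin{equation}\label{egood}
|\Phi_0(y)|\le\theta k/4\quad\text{and}\quad\langle\eta_0,F_y\rangle\le z\theta k
\qquad\text{for all }y\in\Lambda,
\end{equation}
outside an event of probability at most $Cn^de^{-ck^2}$, which is negligible.

Next we show that $h\le\theta k$ outside a negligible event. Since
$G(y,y')\le C(1+\|y-y'\|)^{2-d}$, every set $S$ of $j$ sites has
$\mathcal E(S)\le Cj^{2/d-1}$. Inequality \eqref{eexp} with
$\beta=-\theta/(16dC_1\mathcal E(S))$ gives
\[
\IP\bigl[\Phi(S)-\Phi_0(S)\le-\theta k/4,\ u^*\le C_1k\bigr]
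\le\exp\Bigl(-\frac{\theta^2k}{128\,dC_1\mathcal E(S)}\Bigr).
\]
Fix $j$ so large that the right-hand side is at most $\sigma_1^k$. There are at most
$|\Lambda|^j$ sets $S$. In view of \eqref{egood}, outside a negligible event the set
$S_0=\{y\in\Lambda:\Phi(y)\le-\theta k/2\}$ has fewer than $j$ sites.

Write $h=h_1+h_2$, where $h_1$ comes from the restriction of $\eta$ to $S_0$. Since
$\eta\ge-M$, we have $h_1\le jM/\gamma_d$. As in Step 2, either $h_2\equiv0$, or
$h_2$ attains its maximum at a site outside $S_0$ where $\eta<0$. At that site
$h_2\le h=-\Phi<\theta k/2$. Thus $h\le\theta k$ for large $k$, as claimed.

Finally, a move from $x$ multiplies $\exp\langle\eta_i,F_y\rangle$ by a factor whose
conditional mean is $1$ if $x\ne y$. If $x=y$, this mean is
$1-z/(1+zG(y,y))\le\sigma_1$. Hence
\[
\sigma_1^{-u_i(y)}\exp\langle\eta_i-\eta_0,F_y\rangle
\]
is a supermartingale. Outside the negligible events above, we have
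\[
\langle\eta-\eta_0,F_y\rangle\ge-zh(y)-z\theta k\ge-2z\theta k.
\]
By Markov's inequality, the probability that this bound holds and $u(y)\ge k-M$ is
at most $\sigma_1^{k-M}e^{2z\theta k}\le C\sigma^k$. Summing over $y\in\Lambda$ and
using \eqref{eleast} completes the proof. \qed

\end{document}
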